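# A Constant-Factor Approximation for Directed Orienteering

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Directed Orienteering we seek an $s$–$t$ walk of length at most a given budget that collects maximum vertex profit. We give a deterministic polynomial-time constant-factor approximation. The best previous ratio was $O(\log n)$. We also obtain a constant-factor approximation for asymmetric $k$-TSP, and a Lagrangian-multiplier-preserving constant-factor approximation for prize-collecting asymmetric TSP. The proof builds on Svensson's idea of obtaining global connectivity from local connectivity while charging a connected subgraph only to the vertices it visits.

## 1. Introduction

Let $G=(V,E)$ be a digraph with $n$ vertices, arc costs $c\ge0$ and vertex profits $\pi\ge0$. For a walk $W$, the cost $c(W)$ counts arcs with multiplicity, while the profit $\pi(W)$ counts each visited vertex once.

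- **Directed Orienteering.** Given $s,t,L$, maximize $\pi(W)$ over $s$–$t$ walks with $c(W)\le L$.
- **Asymmetric Quota TSP.** Given $r,Q$, minimize $c(W)$ over closed walks through $r$ with $\pi(W)\ge Q$. The case of unit profits is **asymmetric $k$-TSP**, also called $k$-Tour.

### Previous results

Undirected orienteering is APX-hard and has constant-factor approximations [3, 1, 5]. For digraphs, Chekuri and Pál [6] gave a logarithmic approximation in quasi-polynomial time. In polynomial time, Chekuri, Korula and Pál [5] obtained $O(\log^2n)$, and Nagarajan and Ravi [11] obtained $O(\log^2 n/\log\log n)$. Bateni and Chuzhoy [2] obtained $O(\log^2n/\log\log n)$ for asymmetric $k$-TSP.

The last two bounds become $O(\log n)$ with the constant-factor algorithm of Svensson, Tarnawski and Végh [13] for the asymmetric TSP (ATSP). To my knowledge these are the best known ratios. Whether Directed Orienteering has a constant-factor approximation is Open Problem 17.9 in the book of Traub and Vygen [15]. It is still reported as open in [4] and, in November 2026, in [17].

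### New results

Let $\alpha\ge 1$ be a constant such that ATSP has a polynomial-time $\alpha$-approximation relative to the Held–Karp relaxation. The published result [14] allows $\alpha=23$. The preprints [16] and [9] allow $\alpha=15$ and $\alpha=13$. Put
$$\rho=204\alpha+152,\qquad \beta=2\rho+2\alpha .$$

In rooted problems we assume $\pi_r=0$. A *tour* is a closed walk through $r$; it need not visit all vertices. A *fractional tour* is a pair $(x,y)\ge0$ in which $x$ is a circulation and
$$x(\delta^-(S))\ge y_v\qquad\text{for all } v\in S\subseteq V\setminus\{r\}.$$
The arc multiplicities and the visited vertices of a tour form a fractional tour. Define
$$\lambda(\pi)=\min\{c\cdot x:\ (x,y)\text{ is a fractional tour},\ \pi\cdot y=1\}.\tag{LP}$$

**Theorem 1.** If (LP) is feasible, one can find in polynomial time a tour $T$ with $\pi(T)>0$ and $c(T)\le\rho\,\lambda(\pi)\,\pi(T)$.

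**Theorem 2.**

1. Directed Orienteering has a polynomial-time $4\rho$-approximation.
2. Asymmetric Quota TSP, and hence asymmetric $k$-TSP, has a polynomial-time $(6\rho+2\alpha+2)$-approximation. The quota is met in full.
3. Given a fractional tour with $y\le1$, one can find in polynomial time a tour $T$ with
$$c(T)+\beta\,\pi(V\setminus V(T))\le\beta\Big(c\cdot x+\sum_{v\ne r}\pi_v(1-y_v)\Big).$$
4. For every fractional tour with $y\le1$, there is a random tour that visits each $v\neq r$ with probability at least $y_v$ and uses each arc $e$ at most $\beta x_e$ times in expectation.

All algorithms are deterministic. I have not optimized the constants.

### Approach and credit

Nagarajan and Ravi [11] approached orienteering through the minimum cost-to-profit ratio. The logarithmic loss comes from keeping only those vertices whose values $y_v$ lie in one dyadic range.

We avoid this loss using Svensson's notion of *lightness* [12]: a connected subgraph should be paid for by the vertices that it actually visits. Section 3 constructs a light closed walk through prescribed terminals. As in [12], one integral circulation with auxiliary vertices enforces local connectivity. We choose a nested family of cuts for which local connectivity already implies global connectivity.

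Sections 4 and 5 apply this inside each set of a laminar dual solution, taking as terminals the vertices with large $y$-value. Lightness gives two possibilities. Either the terminals pay for the walk, or vertices with much smaller $y$-value pay for it. In the second case we spend half of their profit on the walk and transfer the other half to a vertex whose $y$-value is at least twice as large. This does not increase $\lambda$, so repeated transfers cause no accumulated loss.

Laminar duals, contraction of tight sets and the two-layer graph come from [13]. Strongly connected laminar sets and the paths in Step 1 of Lemma 7 come from [14]. Section 6.1 adapts the excess argument of [3, 1, 11].

## 2. Preliminaries

All data are rational. Parallel arcs are allowed, loops are deleted, and a single vertex counts as a closed walk. By deleting closed subwalks, any closed walk can be shortened to at most $n^2$ arcs without losing a vertex.

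We use integrality of minimum-cost circulations with integral arc and node bounds. We also use the equivalence of separation and optimization, including the computation of an optimal dual solution of polynomial support [8].

The splitting-off theorem of Frank [7] and Jackson [10] says the following. In an Eulerian digraph, the arcs entering and leaving any given vertex can be paired and shortcut so that all local arc-connectivities among the other vertices are preserved. Scaling a circulation to integers and splitting off all vertices outside a set $Y$ gives the next fact, which we use only in the analysis.

**Fact 3.** Let $x$ be a circulation and $Y$ a nonempty vertex set. There is a finite family of positively weighted walks, called *ears*, each with distinct ends in $Y$ and no internal vertex in $Y$, such that:

- the total weighted use of each arc $e$ is at most $x_e$;
- at each vertex of $Y$, the ears starting there and the ears ending there have equal weight;
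- for $v\in U\subset Y$ and $w\in Y\setminus U$, the ears from $Y\setminus U$ to $U$ have weight at least the maximum $w$–$v$ flow under capacities $x$.

**Fact 4.** Let $K$ be a nonempty vertex set in a digraph with nonnegative costs. Suppose a circulation $f$ satisfies $f(\delta^-(U))\ge1$ whenever $\emptyset\ne U\cap K\ne K$. Then one can find in polynomial time a closed walk visiting all of $K$ whose cost is at most $\alpha$ times the cost of $f$.

Indeed, Fact 3 with $Y=K$ gives a Held–Karp solution of no greater cost in the shortest-path metric on $K$. Run the ATSP algorithm on that metric.

## 3. Light walks from local connectivity

**Lemma 5.** Let $D$ be a digraph and $K$ a nonempty set of nodes. Let $h\ge0$ be arc costs, and let $\omega\ge0$ be node weights that vanish on $K$. Give an arc $e=(a,b)$ the length $h(e)+\omega(b)$. Suppose we are given a circulation $f$, and that

- **(L1)** $f(\delta^-(U))\ge1$ whenever $\emptyset\ne U\cap K\ne K$;
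- **(L2)** $f(\delta^-(v))\le1$ whenever $\omega(v)>0$;
- **(L3)** every cycle of $D-K$ has $h$-cost zero.

Then one can find in polynomial time a closed walk $W$ visiting all of $K$ with length at most
$$(3\alpha+1)\,h\cdot f+(2\alpha+7)\,\omega(V(W)).$$

The last term counts only the nodes that $W$ visits, and counts each of them once.

**Proof.**

*Cells.* We define a forest of strongly connected node sets, called cells. Its roots are the strongly connected components of $D-K$. By (L3), all arcs inside a cell have $h$-cost zero.

For a cell $\Gamma$, let
$$d_\Gamma=\max_{a,b\in\Gamma}\ \min\{\omega(V(R)):R\text{ is an $a$–$b$ path in }D[\Gamma]\}.$$
Take a maximizing pair and join it by minimum-weight paths in both directions. This gives a closed walk $H_\Gamma$ in $D[\Gamma]$ with
$$\operatorname{length}(H_\Gamma)\le2d_\Gamma,\qquad d_\Gamma\le\omega(V(H_\Gamma))\le2d_\Gamma.\tag{1}$$
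Fix a node $o_\Gamma$ on $H_\Gamma$, and put $q_\Gamma=\min\{1,f(\delta^+(\Gamma))\}$. Call $\Gamma$ *big* if $q_\Gamma=1$ and *small* otherwise. The children of a big cell are the strongly connected components of $D[\Gamma\setminus V(H_\Gamma)]$. Small cells have no children.

The walks $H_\Gamma$ are pairwise node-disjoint. Every node outside $K$ lies either in a small cell or on $H_\Gamma$ for a big cell $\Gamma$. Put
$$M=\sum_\Gamma q_\Gamma d_\Gamma .$$

*A walk through $K$.* Obtain $D'$ from $D$ by contracting each small cell $\Gamma$ to a node $[\Gamma]$ of weight $d_\Gamma$. Closed walks in $D'$ lift to closed walks in $D$ of no greater length. The image of $f$ still satisfies (L1). By (L2) and (1), its length is at most $h\cdot f+2M$. Fact 4 therefore gives a closed walk $W_0$ in $D$ through all of $K$ with
$$\operatorname{length}(W_0)\le\alpha(h\cdot f+2M).\tag{2}$$
We now attach enough node weight to $W_0$ to pay for $M$.

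*Local connectivity.* Build a network $D^*$ from $D'$ as follows. Add a node $[\Gamma]$ for every big cell. Call all the nodes $[\Gamma]$, big or small, *hubs*.

Let $e$ be an arc of $D'$ with tail $p_0$, and let $\Gamma_1\subset\dots\subset\Gamma_k$ be the big cells that it leaves. Introduce new nodes $p_1,\dots,p_k$ for this arc. For each $i$, add the three arcs
$$(p_{i-1},p_i),\qquad(p_{i-1},[\Gamma_i]),\qquad([\Gamma_i],p_i),$$
all of $h$-cost zero. Move the tail of $e$ to $p_k$, keeping its cost $h(e)$.

Extend $f$ to $D^*$ by sending $f_e/f(\delta^+(\Gamma_i))$ from $p_{i-1}$ to $p_i$ through $[\Gamma_i]$, and the rest of $f_e$ directly. The result is a circulation whose flow through each hub $[\Gamma]$ is $q_\Gamma$.

Consider circulations $F$ in $D^*$ with flow

- exactly $1$ through each big hub,
- at most $1$ through each small hub, and
- at most $1$ through each uncontracted node of $D$ of positive weight.

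Let $M_F=\sum_\Gamma d_\Gamma F(\delta^-([\Gamma]))$. Choose an integral such $F$ minimizing $h\cdot F-M_F$. We may discard cycles that contain no hub, so $F$ has polynomial size. The extension of $f$ is feasible, so $h\cdot F-M_F\le h\cdot f-M$. Hence
$$M\le h\cdot f+M_F,\qquad h\cdot F\le h\cdot f+M_F.\tag{3}$$
Call a cell *used* if $F$ passes through its hub. All big cells are used, and $M_F$ is the sum of $d_\Gamma$ over the used cells.

Map $F$ back to $D$. Place each hub $[\Gamma]$ at $o_\Gamma$. Place the new nodes $p_1,\dots,p_k$ of an arc $e$ at the original tail of $e$ in $D$. A passage through $[\Gamma]$ arrives at some node of $\Gamma$ and departs from some node of $\Gamma$. Realize it by two paths in $D[\Gamma]$, one to $o_\Gamma$ and one from $o_\Gamma$, each of node weight at most $d_\Gamma$. Finally, add $H_\Gamma$ for every used cell. Call the resulting Eulerian multigraph $J$.

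The length of $J$ is at most the sum of four terms:

- $h\cdot F$;
- $2M_F$ for the hub passages, including the weight of the entry node of each used small cell;
- $2M_F$ for the visits of $F$ to uncontracted nodes, by (1) and the node bounds;
- $2M_F$ for the walks $H_\Gamma$.

By (3),
$$\operatorname{length}(J)\le h\cdot f+7M_F.\tag{4}$$

*Global connectivity.* Let $\Gamma$ be used, and let $C$ be the component of $J$ containing $H_\Gamma$. Follow the flow $F$ out of $[\Gamma]$. It runs along the subdivision of an arc $e$ leaving $\Gamma$, until it either traverses $e$ or enters the hub of a proper ancestor $\Gamma'$. Neither the head of $e$ nor $o_{\Gamma'}$ lies in $\Gamma$. Thus $C\not\subseteq\Gamma$.

Since $J$ is Eulerian, $C$ is strongly connected. Suppose $C$ avoided $K$ and the walks $H_{\Gamma'}$ of all proper ancestors $\Gamma'$. Then $C$ would lie in the root cell containing $\Gamma$, then in its child containing $\Gamma$, and so on down to $\Gamma$. This is a contradiction.

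So $C$ meets $K$ or the walk of a proper ancestor. Proper ancestors are big, and hence used. By induction on depth, $J$ connects every used $H_\Gamma$ to $K$.

Let $W$ be an Euler tour of the component of $J\cup W_0$ containing $K$. It contains all the disjoint walks $H_\Gamma$ of used cells, so $\omega(V(W))\ge M_F$. By (2)–(4), its length is at most
$$\alpha(3\,h\cdot f+2M_F)+h\cdot f+7M_F.\qquad\blacksquare$$

## 4. A laminar dual solution

Call $v$ a *terminal* if $\pi_v>0$. In (LP) we need the variables $y_v$ only for terminals. We may drop their sign constraints without changing the optimum. Separation is a minimum-cut problem, so we can compute an optimal solution $(x,y)$. Let $\lambda$ be its value.

If $\lambda=0$, the component of $r$ in the support of $x$ is strongly connected, contains a terminal, and has only zero-cost arcs. Theorem 1 is then immediate.

So assume $\lambda>0$. Each $y_v$ equals the maximum $r$–$v$ flow under capacities $x$, since otherwise we could raise $y_v$ and rescale. Thus terminals outside the support component of $r$ have $y_v=0$, and those inside have $y_v>0$.

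Until the last step of Section 5, **replace $G$ by this component and scale $c$ so that $\lambda=1$**. The restriction of $(x,y)$ is optimal for the smaller graph, because every solution there extends by zeros to the original graph. Now $G$ is strongly connected and $x_e>0$ for every arc.

For $S\subseteq V\setminus\{r\}$, define
$$\tau_S=x(\delta^-(S)),\qquad K_S=\{v\in S\text{ terminal}:y_v>\tau_S/2\},\qquad P_S=\pi(K_S).$$
Every terminal $v\in S$ has $y_v\le\tau_S$.

**Lemma 6.** One can compute in polynomial time a nonempty laminar family $\mathcal L$ of subsets of $V\setminus\{r\}$, with weights $z_S>0$, that has the following properties. Write
$$\ell(e)=\sum_{S\in\mathcal L:\,e\in\delta^-(S)}z_S .$$

- **(D1)** $\ell(W)=c(W)$ for every closed walk $W$ in $G$.
- **(D2)** $G[S]$ is strongly connected for every $S\in\mathcal L$.
- **(D3)** Every $S\in\mathcal L$ contains a terminal $u$ with $y_u=\tau_S>0$. In particular, $\tau$ is monotone under inclusion on $\mathcal L$.
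- **(D4)** For every $S\in\mathcal L$, the sets $S'\in\mathcal L$ with $S'\subseteq S$ and $\tau_{S'}>\tau_S/2$ have total weight at most $P_S$.

**Proof.** The optimal dual solutions consist of potentials $\varphi$ and numbers $z_{S,v}\ge0$, for terminals $v\in S\subseteq V\setminus\{r\}$, satisfying
$$\sum_S z_{S,v}=\pi_v,\qquad \sum_{S:\,(a,b)\in\delta^-(S)}z_S\le c(a,b)+\varphi_a-\varphi_b,\tag{5}$$
where $z_S=\sum_vz_{S,v}$. Let $\mathcal L=\{S:z_S>0\}$.

Complementary slackness makes every arc constraint tight, which gives (D1). It also shows that $z_{S,v}>0$ implies $y_v=\tau_S$, which gives (D3). If $S'$ is counted in (D4) and $z_{S',v}>0$, then $v\in K_S$. So (D4) follows from the equations in (5).

Among the solutions of (5), choose one minimizing $\sum_Sg(|S|)z_S$, where $g(k)=k(2n-k)$. The function $g$ is strictly increasing and strictly concave on $[0,n]$.

The indicator vectors of $\delta^-(S)$ and $\delta^+(S)$, and their average, differ from each other only by potential differences. So we may use any of these three forms to check that an exchange preserves (5).

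Suppose $z_{S,v},z_{S',w}>0$, where $S$ and $S'$ intersect and neither contains the other. Move the same small weight from both pairs as follows.

- If $v\notin S'$ and $w\notin S$, move it to $(S\setminus S',v)$ and $(S'\setminus S,w)$.
- Otherwise, say $v\in S'$. Move it to $(S\cap S',v)$ and $(S\cup S',w)$.

In both cases, no arc crosses more of the two new sets than of the two old ones, ignoring direction. So (5) is preserved after adjusting $\varphi$, and the objective strictly decreases. Hence $\mathcal L$ is laminar.

Next let $z_{S,v}>0$. The set $S'$ of vertices that can reach $v$ in $G[S]$ satisfies $\delta^-(S')\subseteq\delta^-(S)$. If $S'\ne S$, moving weight to $(S',v)$ decreases the objective. So $S'=S$. The same argument with $\delta^+$ shows that $v$ reaches all of $S$. This proves (D2).

Finally, the dual of our selection problem maximizes $\pi\cdot y'-c\cdot x'$ over circulations $x'$ and free $y'$, subject to
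$$y'_v\le x'(\delta^-(S))+g(|S|).$$
Here $g(|S|)=|S|(n-|S|)+n|S|$ is a cut capacity: take the complete digraph with unit capacities, and add an arc of capacity $n$ from $r$ to each other vertex. Separation is again a minimum-cut problem, so $z$ can be computed in polynomial time [8]. $\blacksquare$

## 5. Proof of Theorem 1

Let $\kappa=34\alpha+24$, so that $\rho=2(3\kappa+4)$. For $a\in S\in\mathcal L$, put
$$\sigma(S,a)=\sum_{S'\in\mathcal L:\ a\in S'\subseteq S}z_{S'}.$$
If an arc $e$ enters $S$ at $a$, this is the part of $\ell(e)$ due to $S$ and its subsets.

A **certificate** for $S\in\mathcal L$ consists of

- **(C1)** for all $a,b\in S$, an $a$–$b$ path $R$ in $G[S]$ with $\sigma(S,a)+\ell(R)\le2P_S$;
- **(C2)** a closed walk $T_S$ in $G[S]$ that visits all of $K_S$ and has $\ell(T_S)\le\kappa P_S$.

Suppose a closed walk meets a certified set $S$. We can *attach* $T_S$ to it using two paths from (C1). The walk then visits all of $K_S$, and its cost has increased by at most $(\kappa+4)P_S$.

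A **transfer** consists of a terminal $u$, a nonempty set $I$ of terminals, and a closed walk $Z$ visiting $I\cup\{u\}$, such that
$$y_v\le y_u/2\quad(v\in I),\qquad c(Z)\le(3\kappa+4)\,\pi(I).$$

**Lemma 7.** Let $S\in\mathcal L$, and suppose all members of $\mathcal L$ strictly inside $S$ have certificates. Then one can find in polynomial time either a certificate for $S$ or a transfer.

**Proof.** Write $\tau=\tau_S$, $K=K_S$ and $P=P_S$. Choose $u\in K$ with $y_u=\tau$.

Call a member $S'\subseteq S$ of $\mathcal L$ *high* if $\tau_{S'}>\tau/2$ and *low* otherwise. The set $S$ itself is high. By (D4), the high sets have total weight at most $P$. A low set contains no vertex of $K$. By (D3) and laminarity, it is contained in every high set that it meets.

Let $\mathcal B$ be the family of maximal low sets. For a walk $W$, put
$$X(W)=\sum_{B\in\mathcal B:\ W\text{ meets }B}P_B .$$
We will use the following observation twice.

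> $(*)$ A closed walk $W$ through $u$ with $X(W)>0$ and $\ell(W)\le2\kappa X(W)$ yields a transfer.

To see this, attach $T_B$ for every $B\in\mathcal B$ that $W$ meets, and let $I$ be the union of the corresponding sets $K_B$. Then $\pi(I)=X(W)$, and every $v\in I$ has $y_v\le\tau/2$. The total cost is at most $(3\kappa+4)X(W)$.

**Step 1: the paths (C1).** For $a,b\in S$ there is an $a$–$b$ path in $G[S]$ that meets each member of $\mathcal L$ in at most one contiguous segment. This follows from (D2) by induction: contract the maximal members strictly inside $S$, take a simple path, and expand the contracted sets recursively.

In this path, replace the segment in each $B\in\mathcal B$ by the (C1) path of $B$ with the same ends. Call the result $R_{ab}$. In $\sigma(S,a)+\ell(R_{ab})$, each high set is counted at most once. The sets inside a visited $B$, including $B$, contribute at most $2P_B$. Thus
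$$\sigma(S,a)+\ell(R_{ab})\le P+2X(R_{ab}).$$

If $X(R_{ab})\le P/2$ for all $a,b$, we have (C1). Otherwise choose a violating pair and concatenate $R_{ua},R_{ab},R_{bu}$ into a closed walk $W$. Then $X(W)>P/2$ and
$$\ell(W)\le3P+6X(W)\le12X(W),$$
so $(*)$ gives a transfer. From now on assume that (C1) holds for $S$.

**Step 2: an instance of Lemma 5.** Partition $S\setminus K$ into *blocks*: the sets in $\mathcal B$, and the remaining single vertices. The nodes of $D$ are the vertices of $K$ and two copies $B^0,B^1$ of each block $B$. Put $\omega(B^0)=\omega(B^1)=2P_B$ for $B\in\mathcal B$. All other nodes have weight zero.

Each arc $e$ of $G[S]$ that is not inside a block gives arcs of $D$ as follows.

- If an end of $e$ is in $K$, include $e$ between all copies of its ends.
- If $e$ goes from a block $B$ to a block $C$, include $(B^0,C^1)$. Also include $(B^0,C^0)$ if $e$ enters no high set, and $(B^1,C^1)$ if $e$ leaves no high set.

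The $h$-cost of each copy is the total weight of the high sets that $e$ enters. Finally, add *virtual arcs* of $h$-cost $2P$ in both directions between $u$ and every other node.

A cycle of $D-K$ stays in one layer. It therefore enters no high set, or leaves no high set. Being closed, it then does neither, so its $h$-cost is zero. This is (L3).

**Step 3: a circulation satisfying (L1), (L2) and $h\cdot f\le10P$.** Apply Fact 3 to $x$ with $Y=K\cup\{r\}$.

Let $S'$ be high. By (D3), it contains a vertex $v\in K$ with $y_v=\tau_{S'}$. So the ears that start outside $S'$ and end inside it have weight at least $\tau_{S'}=x(\delta^-(S'))$. Each of them enters $S'$ at least once. By the capacity bound, their weight is exactly $\tau_{S'}$, each enters exactly once, and no other ear enters $S'$. By balance, the corresponding statement holds for leaving $S'$. Hence **each ear crosses the boundary of each high set at most once**.

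Moreover, an ear cannot enter a high set $S_1$ and leave a high set $S_2$ on a later arc. If it did, its first vertex would lie in $S_2\setminus S_1$, its last vertex in $S_1\setminus S_2$, and the head of the entering arc in $S_1\cap S_2$. This contradicts laminarity.

Map each ear to $D$, using layer $0$ until the ear first enters a high set and layer $1$ from then on. The previous paragraph shows that the required arcs exist.

Since $S$ is high, an ear with both ends in $K$ stays in $S$. For an ear starting at $r$, replace the part up to its first vertex in $S$ by a virtual arc from $u$. For an ear ending at $r$, replace the part after its last vertex in $S$ by a virtual arc to $u$. Omit the virtual arc if it would be a loop. Each of these two kinds of ears has total weight $\tau$.

Let $f$ be $2/\tau$ times the weighted sum of the mapped ears. It is a circulation, and we check the three properties.

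- For (L1), we may assume $u\notin U$ by balance. Choose $v\in U\cap K$. The ears from $Y\setminus U$ to $K\cap U$ have weight at least $y_v>\tau/2$, and their images all enter $U$.
- For (L2), each entry into a copy of $B\in\mathcal B$ corresponds to a use of an arc of $\delta^-(B)$, and $\tau_B\le\tau/2$.
- Before scaling, the nonvirtual arcs cost at most $\sum_{S'\text{ high}}z_{S'}\tau_{S'}\le P\tau$, and the virtual arcs cost at most $4P\tau$. So $h\cdot f\le10P$.

Since such a circulation exists, we can find one by linear programming, separating (L1) by minimum cuts.

**Step 4: the walk (C2).** Apply Lemma 5 and lift its closed walk to $G[S]$. Replace each virtual arc by a (C1) path of $S$, choosing any vertex of the block as its end if necessary. Replace each visit to a copy of $B\in\mathcal B$ by a (C1) path of $B$. The weight $2P_B$ pays both for that path and for the low sets entered on arrival.

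So the $\ell$-cost of the lifted walk $W$ is at most the length of the walk in $D$. The walk $W$ visits all of $K$, and it meets every block of which a copy was visited. Hence the visited nodes of $D$ have total weight at most $4X(W)$, and
$$\ell(W)\le10(3\alpha+1)P+4(2\alpha+7)X(W)\le\kappa\max\{P,\,2X(W)\}.$$
If $X(W)\le P/2$, then $W$ satisfies (C2). Otherwise $(*)$ gives a transfer. $\blacksquare$

**Proof of Theorem 1.** We use induction on the number of terminals. Compute $(x,y)$ and $\mathcal L$ as in Section 4. Apply Lemma 7 to the members of $\mathcal L$ in order of increasing size, stopping if a transfer is found.

*Case 1: every set receives a certificate.* Contract the maximal members of $\mathcal L$. Take a simple path from $r$ to one of them and a simple path back. Let $X>0$ be the sum of $P_S$ over the maximal sets that these paths meet.

Each such set is entered at most twice. Lifting by (C1) therefore gives a tour of cost at most $4X$. Attach the corresponding walks $T_S$. The resulting tour has profit at least $X$ and cost at most $(\kappa+8)X\le\rho X$. This is the required bound, as costs are scaled so that $\lambda=1$.

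*Case 2: we find a transfer $(u,I,Z)$.* Return to the original graph and the unscaled costs. Then $c(Z)\le\frac\rho2\lambda\,\pi(I)$, where $\lambda=\lambda(\pi)$. Note that $u\notin I$, because $y_u>0$. Define
$$\pi'_u=\pi_u+\tfrac12\pi(I),\qquad \pi'_v=0\quad(v\in I),$$
and leave all other profits unchanged. There are now fewer terminals, and
$$\pi'\cdot y-\pi\cdot y=\sum_{v\in I}\pi_v\,(y_u/2-y_v)\ge0.$$
Hence $\lambda(\pi')\le\lambda$. By induction we find a tour $T'$ with $\pi'(T')>0$ and $c(T')\le\rho\lambda\,\pi'(T')$.

If $T'$ avoids $u$, then $\pi(T')\ge\pi'(T')$, and we return $T'$. Otherwise insert $Z$ at $u$ to obtain a tour $T$. Then
$$\pi(T)\ge\pi'(T')+\tfrac12\pi(I),\qquad c(T)\le\rho\lambda\big(\pi'(T')+\tfrac12\pi(I)\big)\le\rho\lambda\,\pi(T).$$

There are fewer than $n$ transfers. Every modified profit is a sum of original profits, each halved at most $n$ times, so encoding lengths remain polynomial. The algorithm therefore runs in polynomial time. $\blacksquare$

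## 6. Proof of Theorem 2

### 6.1 Directed Orienteering

Scale so that $c$ and $L$ are integral, and let $d$ denote shortest-path distance. We may assume that the instance is feasible and that $\mathrm{OPT}>0$.

Split an optimal walk at the first position where it has collected profit at least $\mathrm{OPT}/2$. Let $m$ be the vertex at that position. Both parts, each including $m$, have profit at least $\mathrm{OPT}/2$. Put
$$\varepsilon=\tfrac12\big(L+\tfrac12-d(s,m)-d(m,t)\big)>0.$$
One of the two parts, with ends $(a,b)\in\{(s,m),(m,t)\}$, has cost at most $d(a,b)+\varepsilon$. The algorithm tries all choices of $m$ and $(a,b)$, and returns the best feasible walk found.

Let
$$U=\{v:d(a,v)+d(v,b)\le d(a,b)+\varepsilon\}.$$
Give the arcs of $G[U]$ the reduced costs
$$c'(v,w)=d(a,v)+c(v,w)-d(a,w)\ge0.$$
Add a new root $r$. For every $v\in U$, add an arc $(r,v)$ of cost $0$ and an arc $(v,r)$ of cost $\varepsilon$.

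The chosen part of the optimal walk lies in $U$. It gives a tour of $c'$-cost at most $2\varepsilon$ and profit at least $\mathrm{OPT}/2$. So Theorem 1 finds a tour $T$ with
$$c'(T)/\pi(T)\le4\rho\varepsilon/\mathrm{OPT}.$$

Delete the visits of $T$ to $r$. Cut each remaining piece greedily into maximal consecutive segments of reduced cost at most $\varepsilon$, dropping the arcs between segments. Every segment except the last of its piece costs more than $\varepsilon$ together with the following arc. Each piece also pays $\varepsilon$ to return to $r$. Thus there are at most $c'(T)/\varepsilon$ segments, and one of them has profit at least $\mathrm{OPT}/(4\rho)$.

Suppose this segment runs from $v$ to $w$. Prepend a shortest $a$–$v$ path and append a shortest $w$–$b$ path. The resulting walk has original cost at most
$$\varepsilon+d(a,w)+d(w,b)\le d(a,b)+2\varepsilon .$$
Complete it to an $s$–$t$ walk by using a shortest path for the other part. The total cost is at most $L+\frac12$, and hence at most $L$ by integrality. $\blacksquare$

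### 6.2 Quota TSP and $k$-TSP

Let $\Delta\le\mathrm{OPT}$ be the largest value of $d(r,v)+d(v,r)$ on an optimal tour. We try all possible values. Delete the vertices with a larger value. Then find a cheapest fractional tour with $y\le1$ and $\pi\cdot y\ge Q$. It satisfies $c\cdot x\le\mathrm{OPT}$.

Let $K_0=\{v:y_v\ge\frac12\}$. Fact 4, applied to $2x$ and $K_0\cup\{r\}$, gives a tour $T_0$ through $K_0$ of cost at most $2\alpha\,c\cdot x$. Put $Q'=Q-\pi(K_0)$. If $Q'\le0$, we are done. Otherwise note that $\sum_{v\notin K_0}\pi_vy_v\ge Q'$.

Maintain a set $C$ of collected vertices outside $K_0$, initially empty. Let $\pi'$ equal zero on $K_0\cup C$ and $\pi$ elsewhere. While $\pi(C)<Q'$, we have
$$\pi'\cdot y\ge Q'-\pi(C)/2\ge Q'/2.$$
So Theorem 1 gives a tour $T$ with $\pi'(T)>0$ and
$$c(T)\le2\rho\,\mathrm{OPT}\cdot\pi'(T)/Q'.$$
If $\pi'(T)<Q'$, add $T$ to the solution, update $C$, and continue. If the loop ends in this way, then $\pi(C)<2Q'$, and the added tours cost at most $4\rho\,\mathrm{OPT}$.

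Suppose instead that some $T$ has $\pi'(T)\ge Q'$. We claim that $T$ has a subwalk of $\pi'$-profit at least $Q'$ and cost at most $6\rho\,\mathrm{OPT}$. This is clear if a single vertex of $T$ has $\pi'$-profit at least $Q'$.

Otherwise, order the vertices of $T$ by first visit. Group them greedily into $j\ge1$ consecutive groups with profit in $[Q',2Q')$, and a remainder of profit less than $Q'$. Then $\pi'(T)\le3jQ'$. The groups span disjoint portions of $T$, so one portion costs at most $c(T)/j\le6\rho\,\mathrm{OPT}$. This proves the claim.

Connect both ends of this subwalk to $r$ at total cost at most $2\Delta$, and return it together with $T_0$ alone. In every case the quota is met at cost at most $(6\rho+2\alpha+2)\,\mathrm{OPT}$. $\blacksquare$

### 6.3 Prize collecting and random tours

Given a fractional tour with $y\le 1$, define $K_0,T_0,C$ and $\pi'$ as in Section 6.2. While $\pi'\cdot y>2\rho\,c\cdot x$, Theorem 1 gives a tour of positive $\pi'$-profit whose cost is at most half that profit. Add it to the solution and update $C$.

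After at most $n$ steps, the combined tour $T$ satisfies
$$c(T)\le2\alpha\,c\cdot x+\tfrac12\pi(C),\qquad \pi\cdot y\le\pi(K_0)+\tfrac12\pi(C)+2\rho\,c\cdot x.$$
Since $\pi(T)\ge\pi(K_0)+\pi(C)$, we obtain
$$\pi(T)-c(T)\ge\pi\cdot y-\beta\,c\cdot x.\tag{6}$$
Applying (6) with profits $\beta\pi$ proves part 3.

For part 4, let $\chi^T$ be the arc-multiplicity vector of a tour $T$. Consider the convex hull of the vectors $(\chi^T,-\mathbf 1_{V(T)\setminus\{r\}})$, plus the nonnegative orthant. This is a rational polyhedron, because tours with at most $n^2$ arcs suffice. If it did not contain $(\beta x,-y)$, a separating hyperplane would give rational $c,\pi\ge0$ for which every tour violates (6). So it contains $(\beta x,-y)$, and the corresponding convex combination is the required distribution. $\blacksquare$
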